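\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\I}[1]{\left\langle #1\right\rangle}

\title{Uniqueness and rate of convergence of cylindrical tangent cones of Einstein and G$_2$ limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The theorem of Colding and Minicozzi on tangent cones of Einstein manifolds is extended to non-isolated singularities. At almost every point of the $k$-th singular stratum of a noncollapsed Einstein limit, if one tangent cone is $\R^k\times C(Y)$ with $Y$ smooth, then the tangent cone is unique and the convergence is at least logarithmic. No stability, integrability or K\"ahler condition is imposed on $Y$.
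\end{abstract}

\section{Introduction}

Analysis on singular spaces with special holonomy usually starts from the assumption that the metric approaches a fixed cone at a polynomial rate, as in \cite{KarigiannisLotay}. Chen \cite{Chen} showed that this is a real restriction. Using the method of Adams and Simon \cite{AdamsSimon}, he found a G$_2$ metric which approaches the cone over the flag manifold only at the rate $|\ln r|^{-1}$. Non-polynomial convergence also occurs on limits of Calabi-Yau manifolds \cite{Zhang}. What remains true in general is the theorem of Colding and Minicozzi \cite{ColdingMinicozzi}, which extends earlier work of Cheeger and Tian \cite{CheegerTian}: if one tangent cone at a point of a noncollapsed Einstein limit has a smooth link, then the tangent cone is unique and the convergence is at least logarithmic.

A smooth link forces the singularity to be isolated. Along a $k$-dimensional singular stratum the basic model is instead a cylindrical cone $\R^k\times C(Y)$. For example, a G$_2$ space may have nodal Calabi-Yau singularities along a curve. Before any rate can be discussed, one has to know whether the rescalings converge at all.

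This is known for polarized K\"ahler-Einstein limits, by the algebraic method of Donaldson and Sun \cite{DonaldsonSun}. Outside K\"ahler geometry, the results known to me concern flat cones. Jiang and Naber \cite{JiangNaber} and Cheeger, Jiang and Naber \cite{CJN} proved that the cone $\R^{n-4}\times\R^4/\Gamma$ is unique $\cH^{n-4}$-almost everywhere. Huang and Ozuch \cite{HuangOzuch} proved that $\R\times\R^4/\Gamma$ is always unique in dimension five. On the lower strata, it is shown in \cite{CJN} that at $\cH^k$-almost every point all tangent cones split off $\R^k$. This does not prevent the other factor from drifting with the scale, and under a lower Ricci bound alone it can drift \cite{CJN}. Einstein manifolds $Y$ often have moduli or obstructed deformations, so there is room for such a drift.

There are two problems in extending the argument of Colding and Minicozzi. The first is that the link of $\R^k\times C(Y)$ is singular. Near the axis $\R^k$, the space may contain bubbles about which nothing is known, so no deformation theory is available there. The second is that the inequality which can be proved involves $k+1$ different centres, so it is not a differential inequality at any one point. If $\theta(x,r)$ denotes the volume ratio, it reads in the Ricci-flat case
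\begin{equation}\label{Intro}
|\theta(x_0,r)-\theta(\R^k\times C(Y))|\le C\Big(\sum_{j=0}^k\big(\theta(x_j,r)-\theta(x_j,\Lambda r)\big)\Big)^{\gamma},\qquad \gamma>\tfrac12.
\end{equation}
Here $x_0,\dots,x_k$ are independent points near the axis and $\Lambda$ is a fixed constant. Its proof has two steps:

(1) Find a conservation law which moves the computation of the volume ratio away from the axis. The error must be quadratic in the deviation from the cone, whatever the bubbles are.

(2) Identify the conserved quantity, away from the axis, with the Einstein-Hilbert functional of a metric on $Y$. This functional satisfies a \L ojasiewicz inequality.

Step (1) is carried out in Section 3 and step (2) in Section 4. The idea of a \L ojasiewicz inequality whose right hand side also measures the failure of translation invariance is due to Simon \cite{Simon95}, for harmonic maps. See Fang and Li \cite{FangLi} for cylindrical singularities of the Ricci flow, where the model is smooth. The second problem is solved by counting scales in the manner of Cheeger and Naber \cite{CheegerNaber13}.

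Let $\cS^k$ be the set of points at which no tangent cone splits off $\R^{k+1}$. Call $Y$ integrable if the nearby Einstein metrics in the Ebin slice form a manifold tangent to the space of all infinitesimal Einstein deformations. The main theorem, proved in Section 5, is the following:

\begin{theorem}\label{Main}
Let $X$ be a pointed Gromov-Hausdorff limit of complete Einstein manifolds $(M_i^n,p_i)$ with Einstein constants in $[-(n-1),n-1]$ and $\Vol B_1(p_i)\ge v>0$. Let $1\le k\le n-4$.

(i) For $\cH^k$-almost every $x\in\cS^k$ the following holds. If one tangent cone at $x$ is $\cC=\R^k\times C(Y)$ with $Y$ a smooth closed manifold, then $\cC$ is the only tangent cone at $x$. Moreover, there are $C,\beta>0$ such that for all small $r$,
\[d_{GH}\big(r^{-1}B_r(x),B_1^{\cC}\big)\le C|\ln r|^{-\beta}.\]
If $Y$ is integrable, then $|\ln r|^{-\beta}$ can be replaced by $r^\beta$.

(ii) Let $\Omega_k$ be the set of points at which every tangent cone that splits off $\R^k$ has the form $\R^k\times C(Y)$ with $Y$ smooth. Then at all points of $\Omega_k$ outside a set of Hausdorff dimension at most $k-1$, the tangent cone is unique, has this form, and is approached at the rates in (i).
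\end{theorem}

The hypothesis in (ii) can often be read off from the volume density.

\begin{corollary}\label{Holonomy}
Let $n\ge6$. At the points of $X$ with volume density greater than $1/2$, the tangent cone is unique, with the rates above, outside a set of dimension at most $n-6$. If the $M_i$ have holonomy in G$_2$ or Spin(7), this set has dimension at most $n-7$.
\end{corollary}

The three-dimensional ordinary double point has density $16/27$. So on a limit of G$_2$ manifolds, nodal tangent cones are unique outside a set of dimension zero. Theorem \ref{Main}(i) also covers curves of flag manifold singularities in limits of Spin(7) manifolds. There the proof gives the rate $|\ln r|^{-1}$ of Chen's example, in an $L^1$ distance. Nothing is claimed at the exceptional points, or when $Y$ itself is singular.

\section{Notations and definitions}

For $0<\kappa\le1$, let $\cM(\kappa)$ be the class of noncollapsed pointed limits of complete $n$-manifolds with $\Ric=\lambda g$, $|\lambda|\le(n-1)\kappa$. It contains these manifolds themselves. Let $V_\kappa(r)$ be the volume of an $r$-ball in the space form of curvature $-\kappa$. For $x\in X\in\cM(\kappa)$, define
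\[\theta(x,r)=\frac{\cH^n(B_r(x))}{V_\kappa(r)},\qquad\theta(x)=\lim_{r\to0}\theta(x,r),\qquad W(x,r)=\theta(x)-\theta(x,r)+\kappa r^2.\]
By the Bishop-Gromov inequality, $W$ is positive and increasing in $r$. These quantities are scale invariant if $r^{-1}X$ is regarded as an element of $\cM(\kappa r^2)$. Throughout, $\Lambda=1000$.

The following facts from \cite{Anderson,Colding,CheegerColding96,CheegerColding97,CheegerNaber15,CJN} will be used.

(a) Volumes of balls converge under noncollapsed convergence. The points with tangent cone $\R^n$ form an open smooth Einstein manifold, the regular set. On it, Einstein manifolds converge smoothly.

(b) Let $\cK$ be a noncollapsed limit of spaces $X_i\in\cM(\kappa_i)$ with $\kappa_i\to0$. If $\theta(z,r)$ is independent of $r$ for some $z\in\cK$, then $\cK$ is a metric cone with vertex $z$. This constant is denoted by $\theta(\cK)$. Every tangent cone at $x$ is of this kind, with $\theta(\cK)=\theta(x)$. The vertices of $\cK$ form its maximal Euclidean factor. Every $z'\in\cK$ has $\theta(z',r)\ge\theta(\cK)$, with equality for all $r$ only if $z'$ is a vertex. In particular,
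\begin{equation}\label{Vertex}
\text{if $x_i\in X_i$ converge to $z'$ and $\theta(x_i)=\theta(\cK)$, then $z'$ is a vertex.}
\end{equation}

(c) The set $\cS^k$ has dimension at most $k$. Up to an $\cH^k$-null set, it is a countable union of bi-Lipschitz images of subsets of $\R^k$. A cone as in (b) which splits off $\R^{n-4}$ is $\R^{n-4}\times\R^4/\Gamma$.

The mean value, Sobolev and Poincar\'e inequalities \cite{SaloffCoste}, the Cheng-Yau gradient estimate, and the cutoff functions and segment inequality of \cite{CheegerColding96} hold with uniform constants on the manifolds considered here.

The next proposition is a version, for the volume ratio, of the sharp Poisson regularization in \cite{CJN}. It is important that the first two bounds are linear in $p$.

\begin{proposition}\label{Poisson}
Let $M\in\cM(\kappa)$ be smooth, $\theta(x,1)\ge v$ and $d=d(x,\cdot)$. Suppose that $p=\theta(x,1)-\theta(x,\Lambda)+\kappa$ is small, depending on $n$ and $v$. Then there is a function $f$ on $B_{100}(x)$ with $\Delta f=2n$ and $|f|+|\nabla f|\le C$ such that
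\[\int_{B_{100}(x)}\Big(|f-d^2|+\big||\nabla f|^2-4f\big|+|\nabla^2f-2g|^2\Big)\le Cp,\]
\[|\nabla f|^2\le4f+Cp,\qquad|f-d^2|\le Cp^{\frac1{n+1}},\]
where $C=C(n,v)$.
\end{proposition}
\begin{proof}
For $1\le r\le\Lambda$, the volume of $B_r=B_r(x)$ is $\theta(x,1)+O(p)$ times the Euclidean volume. So for a fixed smooth $\chi$ which is constant on $[0,1]$ and vanishes beyond $\Lambda^2$,
\begin{equation}\label{Radial}
\int_M\chi(d^2)=\theta(x,1)\int_{\R^n}\chi(|z|^2)\,dz+O(p).
\end{equation}
By Laplacian comparison, $2n+C\kappa-\Delta d^2$ is a nonnegative measure on $B_\Lambda$. Test it against a cutoff function of $d$ which equals 1 on $B_{400}$, and use \eqref{Radial}. It follows that $2n-\Delta d^2$ has total variation at most $Cp$ on $B_{400}$.

Solve $\Delta w=2n-\Delta d^2$ with $w\in W^{1,2}_0(B_{400})$. Testing against the truncation of $w$ at height $t$, as in \cite{Stampacchia}, gives $\int_{|w|<t}|\nabla w|^2\le Cpt$. Since $B_{400}$ fills less than half of $B_\Lambda$, the Sobolev inequality applies to this truncation and gives $\Vol\{|w|\ge t\}\le C(p/t)^{n/(n-2)}$. Hence
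\[\int_{t\le|w|<2t}(|w|+|\nabla w|)\le Cp\,(p/t)^{\frac1{n-2}}\quad\text{for }t\ge p.\]
The integral over $\{|w|<p\}$ is at most $Cp$. Summing over $t=2^jp$ gives $\|w\|_{W^{1,1}}\le Cp$.

Let $f=d^2+w$. Then $f-nt^2$ is harmonic on $B_{400}\times\R$, so $f$ and $\nabla f$ are bounded on $B_{300}$. Thus $w$ is Lipschitz there, which gives the last estimate. The function
\[A_0=|\nabla f|^2-4f=\nabla w\cdot(\nabla f+\nabla d^2)-4w\]
is $O(p)$ in $L^1(B_{300})$. By the Bochner formula,
\[\Delta A_0=2|\nabla^2f-2g|^2+2\lambda|\nabla f|^2.\]
Integration against a cutoff function with bounded Laplacian gives the Hessian estimate. The mean value inequality gives $A_0\le Cp$.
\end{proof}

The drift of a cone will be measured by a pointed version of the $L^1$ distortion distance of M\'emoli and Sturm \cite{Memoli,Sturm}. Let $X(x,r)$ be the pointed ball $(B_r(x),r^{-1}d,x)$, with the probability measure proportional to $(1-r^{-2}d(x,\cdot)^2)\cH^n$. For two such balls $(B,d,x)$ and $(B',d',x')$, define
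\[D=\inf_\pi\Big(\iint|d(y,y_1)-d'(y',y_1')|\,d\pi(y,y')\,d\pi(y_1,y_1')+\int|d(x,y)-d'(x',y')|\,d\pi\Big),\]
where $\pi$ runs over the couplings of the two measures. Gluing of couplings gives the triangle inequality. By (a), $D$ is continuous under noncollapsed convergence. Inside $D$, a cone stands for its unit ball about a vertex.

\begin{proposition}\label{Drift}
For balls with $\theta(x,r)\ge v$ and $\kappa r^2\le1$, there is $C=C(n,v)$ such that:

(1) their pointed Gromov-Hausdorff distance, after rescaling, is at most $CD^{\frac1{2n+4}}$;

(2) $D(X(x,r),X(x,r'))\le C\,(W(x,\Lambda r)-W(x,r))^{1/2}$ for $r/2\le r'\le r$.
\end{proposition}
\begin{proof}
(1) Take a coupling $\pi$ of cost at most $D_1>0$, and let $\epsilon=KD_1^{1/(2n+4)}$ with $K$ large. Assume $\epsilon<1$. Every $\epsilon$-ball in $B$ or $B'$ has measure at least $c\epsilon^{n+1}$. Call $(y,y')$ good if
\[|d(x,y)-d'(x',y')|\le\epsilon,\qquad\int|d(y,y_1)-d'(y',y_1')|\,d\pi(y_1,y_1')\le D_1^{1/2}.\]
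The other pairs have measure at most $D_1/\epsilon+D_1^{1/2}<c\epsilon^{n+1}$. So the good pairs project to $\epsilon$-dense subsets of $B$ and $B'$. Since $2D_1^{1/2}/\epsilon<c\epsilon^{n+1}$, for two good pairs $(y,y')$ and $(y_2,y_2')$ there is a pair $(y_1,y_1')$ with $d(y,y_1)\le\epsilon$ at which both integrands are at most $\epsilon$. Hence $|d(y,y_2)-d'(y',y_2')|\le4\epsilon$. This proves (1).

(2) By scaling and continuity, assume that $r=1$ and $X$ is smooth. The number $p$ of Proposition \ref{Poisson} is at most $W(x,\Lambda)-W(x,1)$. It may be assumed small, since $D\le3$.

Let $\phi_t$, $0\le t\le\ln2$, be the flow of $-\frac12\nabla f$. By the pointwise estimates, $\phi_t(B_2)$ lies in $B_3$ and contains $B_{e^{-t}}$. The Jacobian of $\phi_t$ is exactly $e^{-nt}$. Since $\frac{d}{dt}(e^{2t}f\circ\phi_t)=-\frac12e^{2t}A_0\circ\phi_t$,
\[\int_{B_2}|e^{2t}d^2\circ\phi_t-d^2|\le Cp.\]
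So $\phi_t$ carries the measure of $X(x,1)$ to that of $X(x,e^{-t})$, up to total variation $Cp$. It defines a coupling for which the second term of $D$ is at most $Cp^{1/2}$. For almost every $(t,y,y_1)$,
\[\Big|\frac d{dt}\big(e^td(\phi_ty,\phi_ty_1)\big)\Big|\le\int|\nabla^2f-2g|,\]
where the integral is taken along the minimal geodesic from $\phi_ty$ to $\phi_ty_1$. By the segment inequality, the first term of $D$ is at most $Cp+C\int_{B_{10}}|\nabla^2f-2g|\le Cp^{1/2}$.
\end{proof}

\section{Estimate for the volume ratio}

Fix a cone $\cC=\R^k\times C(Y)$, where $(Y,g_Y)$ is a closed Einstein manifold other than the round sphere. Its set of vertices is the axis $\R^k$. Let $y$ be the coordinate on $\R^k$ and $\rho$ the distance to the axis. Put
\[l=\dim Y=n-k-1\ge3,\qquad a=\tfrac12(l+1).\]

In this section $M$ runs through a sequence of smooth manifolds in $\cM(\kappa)$, with $\kappa\to0$, which converges to $\cC$ without collapsing. It carries points $x_0,\dots,x_k$ which converge to affinely independent vertices $y_0=0,y_1,\dots,y_k$ with $|y_j|\le2$. The index of the sequence is suppressed, constants are independent of it, and finitely many terms may be discarded. Let
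\[\delta=\kappa+\sum_{j=0}^k\big(\theta(x_j,1)-\theta(x_j,\Lambda)\big).\]
Then $\delta\to0$. The symbol $\equiv$ means equality up to $O(\delta)$, and $\I{F}$ means $\int_{B_{40}(x_0)}F$. Repeated indices $i,j$ are summed from 1 to $k$.

Let $f_j$ be given by Proposition \ref{Poisson} at $x_j$, and let $f=f_0$. The harmonic functions $\frac12(f-f_j+|y_j|^2)$ converge uniformly to $y_j\cdot y$. So fixed linear combinations of them give harmonic functions $u_1,\dots,u_k$ on $B_{90}(x_0)$ with
\[u\to y,\qquad|\nabla u_i|\le C,\qquad\int_{B_{90}(x_0)}|\nabla^2u_i|^2\le C\delta.\]
Define
\[A_{ij}=\nabla u_i\cdot\nabla u_j-\delta_{ij},\qquad A_i=\nabla u_i\cdot\nabla f-2u_i,\qquad A_0=|\nabla f|^2-4f,\]
and $\tr A=A_{ii}$. Their gradients are bounded by $C(|\nabla^2u|+|\nabla^2f-2g|)$. By the Poincar\'e inequality, they differ from their averages on $B_{40}(x_0)$ by $O(\delta^{1/2})$ in $L^2$. The averages tend to zero, because the convergence is smooth away from the axis. After an affine change of $u$ which tends to the identity, the averages of $A_{ij}$ and $A_i$ vanish. Also $A_0$ is bounded and is $O(\delta)$ in $L^1$.

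Now let $b=f-|u|^2$. It converges uniformly to $\rho^2$, and $\Delta b=4a-2\tr A$. Define
\[P_i=\nabla u_i\cdot\nabla b=A_i-2A_{ij}u_j,\qquad Q=|\nabla b|^2-4b=A_0-4A_iu_i+4A_{ij}u_iu_j.\]
Then
\begin{equation}\label{L2}
A_{ij},\ A_i,\ A_0,\ P_i,\ Q=O(\delta^{1/2})\quad\text{in }L^2(B_{40}(x_0)).
\end{equation}

A test function is a fixed smooth function $\psi(u,b)$ on $\R^k\times[-1,\infty)$ which vanishes when $|u|\ge3$ or $b\ge4$. It is also regarded as a compactly supported function on $B_{40}(x_0)$. Write $\partial_i=\partial/\partial u_i$ and $\Delta_u=\partial_i\partial_i$, and define operators on test functions by
\[E=b\partial_b,\qquad L=\Delta_u+4(E+a)\partial_b,\]
\[T\psi=L(b\psi)-4(E+1)\psi=b\Delta_u\psi+4(E+1)(E+a-1)\psi.\]
The operator $L$ is the Laplacian of $\cC$ in the variables $(y,\rho^2)$. In these variables the volume measure of $\cC$ is $\Vol(Y)\,d\omega$, where $d\omega=\frac12b^{a-1}\,du\,db$ on $\{b>0\}$.

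The purpose of this section is the following lemma. It expresses the volume ratio by an integral over a region which stays away from the axis.

\begin{lemma}\label{Transport}
There is a test function $\psi_1$, supported in $\{1<b<2\}$ and with $\int\psi_1\,d\omega\ne0$, such that
\[\I{T\psi_1}\equiv4(a-1)\,\theta(x_0,1)\,\Vol(S^l)\int\psi_1\,d\omega.\]
\end{lemma}

The quantities in \eqref{L2} are in general much larger than $\delta$, so all terms linear in them have to cancel. The proof has four steps.

Step 1: Five identities. Integrating $\dv(\psi\nabla u_i)$ and $\dv(\psi\nabla b)$ gives
\begin{align}
\I{\partial_i\psi}&=-\I{A_{ij}\partial_j\psi}-\I{P_i\partial_b\psi},\label{I1}\\
4\I{(E+a)\psi}&=-\I{P_i\partial_i\psi}-\I{Q\partial_b\psi}+2\I{\tr A\,\psi}.\label{I2}
\end{align}
By the Bochner formula,
\[\Delta A_{ij}=2\nabla^2u_i\cdot\nabla^2u_j+O(\kappa),\qquad\Delta A_i=2\nabla^2u_i\cdot(\nabla^2f-2g)+O(\kappa).\]
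These functions and $\Delta A_0$ are $O(\delta)$ in $L^1$. By the chain rule,
\[\Delta\psi-L\psi=A_{ij}\partial_i\partial_j\psi+2P_i\partial_i\partial_b\psi+Q\partial_b^2\psi-2\tr A\,\partial_b\psi,\]
which is $O(\delta^{1/2})$ in $L^2$. So if $F$ is one of $A_{ij},A_i,A_0$, then
\begin{equation}\label{I3}
\I{FL\psi}\equiv\I{F\Delta\psi}=\I{\psi\Delta F}\equiv0.
\end{equation}
Now use the formulas for $P_i$ and $Q$, together with
\[u_jL\psi=L(u_j\psi)-2\partial_j\psi,\qquad u_iu_jL\psi=L(u_iu_j\psi)-2\delta_{ij}\psi-2u_i\partial_j\psi-2u_j\partial_i\psi.\]
It follows from \eqref{I3} that
\begin{align}
\I{P_iL\psi}&\equiv4\I{A_{ij}\partial_j\psi},\label{I4}\\
\I{QL\psi}&\equiv8\I{P_i\partial_i\psi}-8\I{\tr A\,\psi}.\label{I5}
\end{align}

Step 2: The conservation law. For every test function $\psi$,
\begin{equation}\label{Conservation}
\I{T(E+a)\psi}\equiv0.
\end{equation}
To see this, put
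\[I_1=\I{A_{ij}\,b\,\partial_i\partial_j\psi},\qquad I_2=\I{P_i(E+1)\partial_i\psi},\qquad I_3=\I{\tr A\,(E+1)\psi}.\]
The second expression for $T$ gives
\[T(E+a)=(E+a)T-b\Delta_u,\qquad\partial_bT=L(E+1).\]
By \eqref{I4}, \eqref{I5} and \eqref{I3} respectively,
\[\I{P_i\partial_iT\psi}\equiv4I_1-4I_2,\qquad\I{Q\partial_bT\psi}\equiv8I_2-8I_3,\qquad\I{\tr A\,T\psi}\equiv-4I_3.\]
So \eqref{I2}, applied to $T\psi$, gives $\I{(E+a)T\psi}\equiv-I_1-I_2$. On the other hand \eqref{I1}, applied to $b\partial_i\psi$, gives $\I{b\Delta_u\psi}=-I_1-I_2$. The difference is \eqref{Conservation}.

Step 3: A radial test function. Fix a smooth nonincreasing $\sigma$ with $\sigma(t)=1$ for $t\le2$ and $\sigma(t)=0$ for $t\ge3$. Let
\[\chi=t\sigma''+(\tfrac n2-1)\sigma',\qquad\psi_0=\chi(|u|^2+b)=\chi(f).\]
Then $\int_0^\infty\chi\,t^{n/2-1}dt=-\int_0^\infty\sigma'\,t^{n/2-1}dt>0$, so $\int\psi_0\,d\omega\ne0$. On functions of $t=|u|^2+b$, the operator $L$ acts as $4t\partial_t^2+2n\partial_t$. Therefore
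\[T\psi_0=4(a-1)\chi+4b\big(t\chi''+(\tfrac n2+1)\chi'\big)=4(a-1)\chi+\tfrac14bL^2\sigma.\]
For any function $\zeta$ of one variable, $\Delta\zeta(f)-L\zeta=A_0\zeta''$ is $O(\delta)$ in $L^1$. In particular $\I{L\sigma}\equiv0$. Together with \eqref{I3}, this gives
\[\I{bL^2\sigma}\equiv\I{b\,\Delta(L\sigma)}=\I{(4a-2\tr A)L\sigma}\equiv0.\]
By Proposition \ref{Poisson} and \eqref{Radial},
\begin{equation}\label{Psi0}
\I{T\psi_0}\equiv4(a-1)\I{\chi(d(x_0,\cdot)^2)}\equiv4(a-1)\,\theta(x_0,1)\,\Vol(S^l)\int\psi_0\,d\omega.
\end{equation}

Step 4: Moving the test function. Fix $\zeta\in C_c^\infty(1,2)$ with $\int\zeta(b)b^{a-1}db=1$. Define
\[\psi_1(u,b)=\zeta(b)\int_0^\infty\psi_0(u,t)\,t^{a-1}dt,\qquad\psi(u,b)=\int_0^1(\psi_0-\psi_1)(u,tb)\,t^{a-1}dt.\]
For each $u$, the functions $\psi_0$ and $\psi_1$ have the same integral against $b^{a-1}db$. So $\int\psi_1\,d\omega=\int\psi_0\,d\omega$, and the smooth function $\psi$ vanishes for $b\ge3$. Thus $\psi$ is a test function, and $(E+a)\psi=\psi_0-\psi_1$. By \eqref{Conservation}, $\I{T\psi_1}\equiv\I{T\psi_0}$. Lemma \ref{Transport} now follows from \eqref{Psi0}.

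\section{Calculation on the cross-section}

It remains to compute $\I{T\psi_1}$. The answer involves the functional
\[\Theta(h)=\frac1{2(l-1)}\int_Y\big(R_h-(l-1)(l-2)\big)\,d\Vol_h\]
on metrics on $Y$. Its critical points are the metrics with $\Ric_h=(l-1)h$, and at such a metric it equals the volume. Say that $Y$ has exponent $\gamma\in(\frac12,1]$ if, for some $C$ and $N$ and all $h$ in a $C^\infty$ neighbourhood of $g_Y$,
\begin{equation}\label{Exponent}
|\Theta(h)-\Vol(Y)|\le C\,\|\Ric_h-(l-1)h\|_{C^N}^{2\gamma}.
\end{equation}
This section is devoted to the precise form of \eqref{Intro}:

\begin{lemma}\label{Lojasiewicz}
Suppose that $Y$ has exponent $\gamma$. Let $X_i\in\cM(\kappa_i)$, with $\kappa_i\to0$, converge to $\cC$ without collapsing. Let $x_{i,0},\dots,x_{i,k}\in X_i$ converge to affinely independent vertices at mutual distances at most 2. Then there is $C_0$ such that for all large $i$,
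\[|\theta(x_{i,0},1)-\theta(\cC)|\le C_0\Big(\kappa_i+\sum_{j=0}^k\big(\theta(x_{i,j},1)-\theta(x_{i,j},\Lambda)\big)\Big)^\gamma.\]
\end{lemma}

The existence of an exponent follows from the usual reduction of Simon \cite{Simon83}.

\begin{proposition}\label{Closed}
Every $Y$ has some exponent $\gamma\in(\frac12,1]$. If $Y$ is integrable, it has exponent 1.
\end{proposition}
\begin{proof}
By the slice theorem \cite{Ebin}, it suffices to consider $h=g_Y+z$, where $z$ is divergence-free and small in a Sobolev space $H^{N+2}$ with $N$ large. Let $G(z)\in H^N$ be the $L^2(g_Y)$-gradient of $\Theta$ on this slice. It is analytic in $z$, and $\|G(z)\|\le C\|\Ric_h-(l-1)h\|_{C^N}$.

The derivative $G'(0)$ is symmetric. At a unit covector $\xi$, its symbol on the tensors with $z(\xi,\cdot)=0$ is a multiple of $z\mapsto z-(\tr z)(g_Y-\xi\otimes\xi)$. This is invertible because $l\ne2$. So $G'(0)$ is Fredholm of index zero. Let $\pi$ be the $L^2$-projection onto its kernel $K$. Then $G+\pi$ has a local analytic inverse $\Psi$.

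The point $z'=\Psi(\pi z)$ satisfies $\|z-z'\|\le C\|G(z)\|$. Hence $\|G\|\le C\|G(z)\|$ on the segment from $z$ to $z'$, and $|\Theta(z)-\Theta(z')|\le C\|G(z)\|^2$. For the same reason, the gradient at $\pi z$ of the analytic function $\Theta\circ\Psi|_K$ is at most $C\|G(z)\|$. The finite-dimensional \L ojasiewicz inequality now gives \eqref{Exponent}.

All critical points lie in $\Psi(K)$. If $Y$ is integrable, they fill a neighbourhood of $0$ in $\Psi(K)$. Then $\Theta\circ\Psi|_K$ is constant, and $\gamma=1$.
\end{proof}

It suffices to prove Lemma \ref{Lojasiewicz} for smooth $X_i$. Indeed, both sides are continuous by (a) and the right hand side is positive, so a counterexample could be approximated by a smooth one. So the notation of Section 3 applies.

Let $U=\{|u|\le4,\ \frac12\le b\le3\}\subset B_{40}(x_0)$. On a neighbourhood of $U$, the metric and the functions $u,b$ converge smoothly. So $(u,b)$ is a fibration on $U$. Its fibres $F$ are diffeomorphic to $Y$, and the metrics $b^{-1}g|_F$ converge smoothly and uniformly to $g_Y$. Write $\Theta(u,b)=\Theta(b^{-1}g|_F)$.

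Let $O_1$ denote any tensor on $U$ which is $O(\delta^{1/2})$ in every $C^N$ norm. On an Einstein manifold the Hessian intertwines $\Delta$ with the Lichnerowicz Laplacian. So $\nabla^2u_i$ and $\nabla^2f-2g$ lie in the kernel of the latter, and they are $O_1$ by interior estimates. Together with \eqref{L2}, this gives
\begin{equation}\label{Outer}
A_{ij},\ P_i,\ Q,\ \nabla^2u_i=O_1,\qquad\nabla^2b=2g-2\,du_i\otimes du_i+O_1.
\end{equation}
By the Ricci identity, $\mathrm{Rm}(\cdot,\cdot)\nabla u_i$ and $\mathrm{Rm}(\cdot,\cdot)\nabla f$ are $O_1$. The vectors $\nabla u_i$ and $\nabla f$ span the normal bundle of $F$. By \eqref{Outer}, the second fundamental form of $F$ is $\mathrm{II}=-\frac1{2b}\,g|_F\otimes\nabla b+O_1$. So the Gauss equation gives
\[\Ric_F=(l-1)\,b^{-1}g|_F+O_1.\]
By \eqref{Exponent},
\begin{equation}\label{Fibre}
\Theta(u,b)=\Vol(Y)+O(\delta^\gamma).
\end{equation}

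The scalar curvature $R_F$ is needed one order more precisely. Let $H=\tr\mathrm{II}$. Let $H'$ be the mean curvature vector of the normal distribution, which is tangent to $F$. Let $K_{\mathrm{mix}}$ be the sum of the sectional curvatures of the planes spanned by one tangent and one normal vector of an adapted orthonormal frame. Walczak's formula \cite{Walczak} states that
\[\dv(H+H')=K_{\mathrm{mix}}+|\mathrm{II}|^2-|H|^2+q,\]
where $q$ is a quadratic form in the $F$-tangential parts of $\nabla_{e}e'$, for normal frame fields $e,e'$. These parts are $O_1$ by \eqref{Outer}, so $q=O(\delta)$. By the Gauss equation,
\[R_F=l\lambda-K_{\mathrm{mix}}+|H|^2-|\mathrm{II}|^2.\]
Hence $R_F=-\dv(H+H')+O(\delta)$.

Write $H=-\frac l2\nabla\ln b+c_i\nabla u_i+c_0\nabla b$, where $c_i,c_0=O_1$. Let $\xi$ be a test function supported in $\{1<b<2\}$. Since $H'\cdot\nabla\xi=0$,
\begin{equation}\label{Scalar}
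\I{\xi R_F}\equiv\I{H\cdot\nabla\xi}\equiv\tfrac l2\I{\xi\Delta\ln b}+\I{c_i\partial_i\xi+4bc_0\partial_b\xi}.
\end{equation}
The Jacobian of the map $(u,b)$ is
\[J=2\sqrt b\,(1+\nu)+O(\delta),\qquad\nu=\tfrac12\tr A+\frac Q{8b}.\]
For $\varphi$ supported in $\{1<b<2\}$, the coarea formula and the first variation of $\Vol(F)$ give
\[\I{J\partial_i\varphi}=\I{Jc_i\varphi},\qquad\I{J\partial_b\varphi}=\I{J\Big(c_0-\frac l{2b}\Big)\varphi}.\]
Take $\varphi=\partial_i\xi/(2\sqrt b)$ in the first formula and $\varphi=2\sqrt b\,\partial_b\xi$ in the second. Since $2+2l=4a$,
\[\I{c_i\partial_i\xi+4bc_0\partial_b\xi}\equiv\I{(1+\nu)\big(\Delta_u\xi+4b\partial_b^2\xi+(2+2l)\partial_b\xi\big)}=\I{(1+\nu)L\xi}.\]
Also $b\Delta\ln b=2(l-1)-2\tr A-Q/b$. Now put $\xi=b\psi$, where $\psi=\psi_1$. Then \eqref{Scalar} becomes
\[\I{b\psi R_F}\equiv\I{(1+\nu)L(b\psi)}+l\I{\Big(l-1-\tr A-\frac Q{2b}\Big)\psi}.\]
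Use the coarea formula again, together with $bR_F=l(l-1)+O_1$. The result is
\begin{align*}
2(l-1)\int\Theta\psi\,d\omega&=\I{\frac J{2\sqrt b}\big(bR_F-(l-1)(l-2)\big)\psi}\\
&\equiv\I{b\psi R_F}-(l-1)(l-2)\I{\psi}+2(l-1)\I{\nu\psi}\\
&\equiv\I{(1+\nu)T_0\psi}-l\I{\Big(\tr A+\frac Q{2b}\Big)\psi}.
\end{align*}
Here, because $2(l-1)=4(a-1)$,
\[T_0\psi=L(b\psi)+2(l-1)\psi=T\psi+4(E+a)\psi=bL\psi+8b\partial_b\psi+4l\psi.\]
The three parts of $\I{(1+\nu)T_0\psi}$ are computed from \eqref{I2}, \eqref{I3} and \eqref{I5} respectively:
\begin{align*}
\I{T_0\psi}&=\I{T\psi}-\I{P_i\partial_i\psi}-\I{Q\partial_b\psi}+2\I{\tr A\,\psi},\\
\I{\tfrac12\tr A\,T_0\psi}&\equiv(l-1)\I{\tr A\,\psi},\\
\I{\frac Q{8b}T_0\psi}&\equiv\I{P_i\partial_i\psi}+\I{Q\partial_b\psi}-\I{\tr A\,\psi}+l\I{\frac Q{2b}\psi}.
\end{align*}
Every term containing $A$, $P$ or $Q$ cancels, and what is left is
\[\I{T\psi_1}\equiv4(a-1)\int\Theta\psi_1\,d\omega.\]
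Comparison with Lemma \ref{Transport} and \eqref{Fibre} gives
\[\theta(x_0,1)\Vol(S^l)=\Vol(Y)+O(\delta^\gamma).\]
Since $\theta(\cC)=\Vol(Y)/\Vol(S^l)$, this is Lemma \ref{Lojasiewicz}.

\section{Proof of Main Theorem}

Let $\cC$ be as in Section 3, and let $Y$ have exponent $\gamma$. Lemma \ref{Lojasiewicz} does not force $W$ to decay at any given point. It does show that the points where $W$ fails to decay at a given scale lie near a $(k-1)$-dimensional plane.

\begin{lemma}\label{Cover}
There is $C_1=C_1(n)$ with the following property. For every $0<\tau\le\Lambda^{-1}$ there is $\epsilon>0$ such that, in any ball $B_r(z)\subset X\in\cM(\kappa)$, the points $x$ satisfying
\begin{equation}\label{Near}
\theta(x)=\theta(\cC),\qquad W(x,r/\epsilon)\le\epsilon,\qquad D(X(x,r),\cC)\le\epsilon,
\end{equation}
\begin{equation}\label{Slow}
W(x,r/\tau)-W(x,\tau r)\le\epsilon\,W(x,r)^{1/\gamma}
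\end{equation}
can be covered by $C_1\tau^{1-k}$ balls of radius $\tau r$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples with $r=1$ and $\epsilon_i\to0$. Let $G_i\subset X_i$ be the sets which can not be covered. By \eqref{Near}, $\kappa_i\to0$. By (b), a subsequence of the $X_i$, based at points of $G_i$, converges to a cone. By Proposition \ref{Drift}(1), this cone is $\cC$. After passing to a further subsequence, the $G_i$ converge to a set $G$ of diameter at most 2. It lies in the axis by \eqref{Vertex}.

If $G$ lay in an affine $(k-1)$-plane, it could be covered by $C_1\tau^{1-k}$ balls of radius $\tau/2$, and $G_i$ could be covered as required. So there are $x_{i,0},\dots,x_{i,k}\in G_i$ with affinely independent limits. Along a subsequence they can be ordered so that $w_i=W(x_{i,0},1)$ is the largest of the numbers $W(x_{i,j},1)$. By Lemma \ref{Lojasiewicz} and \eqref{Slow},
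\[w_i\le C\Big(\sum_{j=0}^k\big(W(x_{i,j},\Lambda)-W(x_{i,j},1)\big)\Big)^\gamma\le C\big((k+1)\epsilon_i\big)^\gamma w_i.\]
Since $w_i>0$, this is impossible for large $i$.
\end{proof}

For $\gamma<1$, let $\beta=\frac{2\gamma-1}{2-2\gamma}$. Say that $x$ is $\gamma$-convergent if for some $C$ and all small $r'\le r$,
\begin{equation}\label{Convergent}
D(X(x,r),X(x,r'))\le C|\ln r|^{-\beta}.
\end{equation}
For $\gamma=1$, the right hand side is replaced by $Cr^c$ for some $c>0$. The property is invariant under rescaling $X$. By Proposition \ref{Drift}(1), at a $\gamma$-convergent point the tangent cone is unique, and the Gromov-Hausdorff estimate of Theorem \ref{Main} holds with a smaller exponent.

\begin{lemma}\label{Trap}
Let $(X_i,z_i)$, with $X_i\in\cM(\kappa_i)$ and $\kappa_i\to0$, converge without collapsing to $\cC$ based at a vertex. Then for every $s>k-1$,
\[\cH^s_\infty\big(\{x\in B_1(z_i):\ \theta(x)=\theta(\cC),\ x\text{ is not $\gamma$-convergent}\}\big)\to0.\]
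\end{lemma}
\begin{proof}
Enlarge $C_1$ so that every ball of radius $r\le1$ can be covered by $C_1\tau^{-n}$ balls of radius $\tau r$. Let $\alpha=(s-k+1)/2n$. Choose $\tau\le\Lambda^{-1}$ with $2C_1\tau^{n\alpha}\le\frac12$, and take $\epsilon$ from Lemma \ref{Cover}. Fix an integer $j_0\ge1$. A small $\epsilon'\le\min(\epsilon,1)$ will be chosen at the end.

Let $G=\{x\in B_1(z_i):\theta(x)=\theta(\cC)\}$. By \eqref{Vertex}, if $i$ is large then all $x\in G$ satisfy
\[W(x,1/\epsilon)\le\epsilon',\qquad D(X_i(x,\tau),\cC)\le\epsilon'.\]
For $x\in G$ and $j\ge1$, write
\[W_j=W(x,\tau^j),\qquad p_j=W_{j-1}-W_{j+1},\qquad D_j=D(X_i(x,\tau^j),\cC).\]
Call the scale $j$ fast for $x$ if $p_j>\epsilon W_j^{1/\gamma}$, and slow otherwise. Let $Z_j$ be the set of $x\in G$ such that $D_1,\dots,D_j\le\epsilon$ and fewer than $\alpha j$ of the scales $1,\dots,j$ are fast.

First, the sets $Z_j$ are small. Divide $Z_j$ into at most $2^j$ classes according to which scales are fast. Cover one class by balls of radius $\tau$, and refine the cover $j$ times. A fast scale multiplies the number of balls by at most $C_1\tau^{-n}$. By Lemma \ref{Cover}, a slow scale multiplies it by at most $C_1\tau^{1-k}$. Therefore
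\[\cH^s_\infty(Z_j)\le C\,(2C_1)^j\,\tau^{(s-k+1-n\alpha)j}\le C2^{-j}.\]
So $Z=\bigcup_{j\ge j_0}Z_j$ has $\cH^s_\infty(Z)\le C2^{-j_0}$, with $C$ independent of $j_0$ and $i$. Since $j_0$ is arbitrary, it suffices to show that every $x\in G\setminus Z$ is $\gamma$-convergent.

Let $x\in G\setminus Z$, and suppose that $D_1,\dots,D_m\le\epsilon$. Then for $j_0\le j\le m$, at least $\alpha j$ of the first $j$ scales are fast. Assume first that $\gamma<1$, and let $q=1/\gamma-1\in(0,1)$. At a fast scale $t$,
\[W_{t-1}\ge W_{t+1}(1+\epsilon W_{t+1}^q).\]
Since $W_{t+1}\le1$, this implies $W_{t+1}^{-q}-W_{t-1}^{-q}\ge c(q,\epsilon)>0$. Summing over the fast scales gives
\[W_{j+1}\le Cj^{-1/q}=Cj^{-1-2\beta}\quad\text{for }j_0\le j\le m.\]
For $j_0+2\le N\le m$, the Cauchy-Schwarz inequality gives
\[\sum_{N\le j<2N,\ j\le m}p_j^{1/2}\le(2NW_{N-1})^{1/2}\le CN^{-\beta}.\]
Hence for all $N\ge j_0+2$,
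\begin{equation}\label{Tail}
\sum_{j=N}^mp_j^{1/2}\le CN^{-\beta},
\end{equation}
with $C$ independent of $m$, $N$ and $\epsilon'$. If $\gamma=1$, a fast scale has $W_{t+1}\le W_{t-1}/(1+\epsilon)$. Then \eqref{Tail} holds with $e^{-cN}$ in place of $N^{-\beta}$, and the same replacement is made below.

By Proposition \ref{Drift}(2), applied a bounded number of times,
\begin{equation}\label{Step}
D(X_i(x,\tau^j),X_i(x,r))\le Cp_j^{1/2}\quad\text{for }\tau^{j+1}\le r\le\tau^j.
\end{equation}
Since $p_j\le\epsilon'$, it follows that
\[D_{m+1}\le\epsilon'+CN\sqrt{\epsilon'}+CN^{-\beta}.\]
Choose $N$ large and then $\epsilon'$ small, so that the right hand side is at most $\epsilon$. By induction, $D_m\le\epsilon$ for all $m$. So \eqref{Tail} holds with $m=\infty$. Together with \eqref{Step}, this proves \eqref{Convergent}.
\end{proof}

By \eqref{Exponent}, normalized Einstein metrics close to $g_Y$ have the same volume as $g_Y$. There are countably many closed manifolds, and the space of metrics on each is separable. So the cones $\R^k\times C(Y)$ with $Y$ smooth have only countably many densities. An exponent can always be decreased, so only rational $\gamma$ need to be considered. Regular points are 1-convergent and can be ignored.

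\begin{proof}[Proof of Theorem \ref{Main}]
(i) Fix a density $\theta_0$ and a rational $\gamma$. Let $Z$ be the set of $x\in\cS^k$ with $\theta(x)=\theta_0$ which have a tangent cone $\R^k\times C(Y)$, with $Y$ smooth of exponent $\gamma$, but which are not $\gamma$-convergent. By Proposition \ref{Closed}, it suffices to show that $\cH^k(Z)=0$.

Suppose not. By (c), a subset of $Z$ is bi-Lipschitz to a subset of $\R^k$ of positive outer measure. By the Lebesgue density theorem, there are $x\in Z$ and $c>0$ such that
\[\cH^k_\infty(Z\cap B_r(x))\ge cr^k\quad\text{for all small }r.\]
Choose $r_i\to0$ such that $(r_i^{-1}X,x)$ converges to $\R^k\times C(Y)$, with $Y$ smooth of exponent $\gamma$. This contradicts Lemma \ref{Trap} with $s=k$.

(ii) The set $\cS^{k-1}$ has dimension at most $k-1$. Every point of $\Omega_k\setminus\cS^{k-1}$ has one of the countably many densities above. Fix such a density $\theta_0<1$. Let $Z$ be the set of $x\in\Omega_k$ with $\theta(x)=\theta_0$ which are not $\gamma$-convergent for any $\gamma$.

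Suppose that $\cH^s(Z)>0$ for some $s>k-1$. By \cite[2.10.19]{Federer}, there are $x\in Z$, $c>0$ and $r_i\to0$ with
\begin{equation}\label{Upper}
\cH^s_\infty(Z\cap B_{r_i}(x))\ge cr_i^s.
\end{equation}
Along a subsequence, $(r_i^{-1}X,x)$ converges to a tangent cone $\cK$. By \eqref{Vertex}, the rescaled sets $Z$ accumulate only at vertices of $\cK$. If the vertices formed a Euclidean space of dimension at most $k-1$, then \eqref{Upper} would fail. So $\cK$ splits off $\R^k$. Since $x\in\Omega_k$, it is $\R^k\times C(Y)$ with $Y$ smooth. Now \eqref{Upper} contradicts Lemma \ref{Trap}. This proves uniqueness and the logarithmic rate.

For the polynomial rate, repeat the last paragraph with the set of points of density $\theta_0$ whose tangent cone is unique and has an integrable $Y$, but which are not 1-convergent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Holonomy}]
Let $\theta(x)>1/2$. By (b), all iterated tangent cones at $x$ have density greater than $1/2$. By (c), those which split off $\R^{n-4}$ are $\R^n$. So an iterated tangent cone $\R^{n-5}\times C(Y)$ is regular away from its axis, which means that $Y$ is smooth. Hence $x\in\Omega_{n-5}$, and Theorem \ref{Main}(ii) applies with $k=n-5$.

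In the G$_2$ and Spin(7) cases, the parallel 3-form or 4-form passes to the regular part of $\R^{n-5}\times C(Y)$. Its contraction with the $n-5$ Euclidean directions is a parallel unit vector field on $C(Y)$. The radial component of this field is a nonzero function $\varphi$ on $Y$ with $\nabla^2\varphi=-\varphi g_Y$. By Obata's theorem, $Y$ is the round sphere. So the iterated tangent cones which split off $\R^{n-5}$ are $\R^n$. As before, it follows that $x\in\Omega_{n-6}$, and Theorem \ref{Main}(ii) applies with $k=n-6$.
\end{proof}

Finally, let $Y$ be the nearly-K\"ahler flag manifold. By Schwahn \cite{Schwahn}, its infinitesimal Einstein deformations are all obstructed at second order. This means that the cubic term of $\Theta\circ\Psi|_K$ in Proposition \ref{Closed} has no nonzero critical point, so $Y$ has exponent $\gamma=3/4$. Then $\beta=1$, and the bound in \eqref{Convergent} is $C|\ln r|^{-1}$. This is the rate of the example in \cite{Chen}.

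\begin{thebibliography}{99}

\bibitem{AdamsSimon} D. Adams and L. Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, Indiana Univ. Math. J. 37 (1988).

\bibitem{Anderson} M. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, Invent. Math. 102 (1990).

\bibitem{CheegerColding96} J. Cheeger and T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996).

\bibitem{CheegerColding97} J. Cheeger and T. Colding, On the structure of spaces with Ricci curvature bounded below. I, J. Differential Geom. 46 (1997).

\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).

\bibitem{CheegerNaber13} J. Cheeger and A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, Invent. Math. 191 (2013).

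\bibitem{CheegerNaber15} J. Cheeger and A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).

\bibitem{CheegerTian} J. Cheeger and G. Tian, On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay, Invent. Math. 118 (1994).

\bibitem{Chen} G. Chen, Rate of asymptotic convergence near isolated singularity of G$_2$ manifold, arXiv preprint (2017).

\bibitem{Colding} T. Colding, Ricci curvature and volume convergence, Ann. of Math. 145 (1997).

\bibitem{ColdingMinicozzi} T. Colding and W. Minicozzi, On uniqueness of tangent cones for Einstein manifolds, Invent. Math. 196 (2014).

\bibitem{DonaldsonSun} S. Donaldson and S. Sun, Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II, J. Differential Geom. 107 (2017).

\bibitem{Ebin} D. Ebin, The manifold of Riemannian metrics, Proc. Sympos. Pure Math. 15 (1970).

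\bibitem{FangLi} H. Fang and Y. Li, Strong uniqueness and rectifiability of generalized cylindrical singularities in Ricci flow, arXiv:2605.17001.

\bibitem{Federer} H. Federer, Geometric measure theory, Springer, 1969.

\bibitem{HuangOzuch} Y. Huang and T. Ozuch, Regularity of Einstein 5-manifolds via 4-dimensional gap theorems, arXiv:2512.21317.

\bibitem{JiangNaber} W. Jiang and A. Naber, $L^2$ curvature bounds on manifolds with bounded Ricci curvature, Ann. of Math. 193 (2021).

\bibitem{KarigiannisLotay} S. Karigiannis and J. Lotay, Deformation theory of G$_2$ conifolds, arXiv:1212.6457.

\bibitem{Memoli} F. M\'emoli, Gromov-Wasserstein distances and the metric approach to object matching, Found. Comput. Math. 11 (2011).

\bibitem{SaloffCoste} L. Saloff-Coste, Aspects of Sobolev-type inequalities, Cambridge University Press, 2002.

\bibitem{Schwahn} P. Schwahn, Coindex and rigidity of Einstein metrics on homogeneous Gray manifolds, arXiv:2203.08005.

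\bibitem{Simon83} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).

\bibitem{Simon95} L. Simon, Rectifiability of the singular set of energy minimizing maps, Calc. Var. Partial Differential Equations 3 (1995).

\bibitem{Stampacchia} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, Ann. Inst. Fourier 15 (1965).

\bibitem{Sturm} K.-T. Sturm, The space of spaces: curvature bounds and gradient flows on the space of metric measure spaces, arXiv:1208.0434.

\bibitem{Walczak} P. Walczak, An integral formula for a Riemannian manifold with two orthogonal complementary distributions, Colloq. Math. 58 (1990).

\bibitem{Zhang} J. Zhang, On polynomial convergence to tangent cones for singular K\"ahler-Einstein metrics, arXiv:2407.07382.

\end{thebibliography}

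\end{document}
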